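% Claude. Autonomous unpublished manuscript
\magnification=1200

\def\R{{\bf R}}
\def\X{{\cal X}}
\def\L{{\cal L}}
\def\E{{\cal E}}
\def\Li{{\rm Lip}}
\def\li{{\rm lip}}
\def\diam{{\rm diam}}
\def\hal{{\vrule height 10pt width 4pt depth 0pt}}
\def\sec#1{\bigskip\bigskip\noindent{\underbar{\bf #1}}\bigskip}
\def\sub#1{\bigskip\noindent{\bf #1}\bigskip}
\def\st#1{\medskip\noindent{\bf #1}}
\def\pf{\medskip\noindent{\it Proof.} }
\def\qed{\hfill\hal\bigskip}

\centerline{\bf Derivations and products: a bi-Lipschitz de Rham theorem}
\footnote{}{{\it Key words and phrases:} bi-Lipschitz map, de Rham
decomposition, derivation, Poincar\'e inequality, quasisymmetric map,
tangent cone.}
\bigskip

{\narrower\noindent
Let $X$ be a complete metric space with a doubling measure and a Poincar\'e
inequality, and suppose that at almost every point no tangent cone has a line
as a bi-Lipschitz factor. We prove that any two bi-Lipschitz product
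decompositions of $X$ have a common refinement. Thus $X$ factors uniquely into
indecomposable spaces, and its bi-Lipschitz homeomorphisms permute the factors.
No group structure is assumed, and the maps need not preserve null sets. We
also extend the product rigidity of quasisymmetric maps from Carnot groups to
Ahlfors regular spaces with a $(1,1)$-Poincar\'e inequality whose iterated
tangent cones do not split.
\bigskip}

\sec{1. Introduction.}

Our starting point is [27], where Weaver attached a module of vector fields
$\X(M)$ to any metric measure space $M$. When these modules are finitely
generated, the module of a product is the direct sum of the contributions of
the factors ([27], Theorem 25). We consider the converse problem. Can the
factors be recovered from the product, if the latter is known only up to
bi-Lipschitz equivalence? For compact spaces this asks whether they are
determined by the Lipschitz algebra.
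\medskip

Euclidean directions are an obstruction. The space $\R\times B$ has the shears
$(t,b)\mapsto(t+f(b),b)$, which do not respect the factors. Even the
equivalence classes of the factors may be ambiguous: a sphere with three holes
and a torus with one hole both become a handlebody of genus two when multiplied
by an interval. One also needs a supply of rectifiable curves, as is shown by
the rotations of $\R^2$ with the metric $|x-y|^{1/2}$.
\medskip

Our main result (Theorem 18 and Corollary 19) is that for spaces with a doubling
measure and a Poincar\'e inequality, Euclidean directions are the only
obstruction. {\it If at almost every point of such a space no tangent cone is
bi-Lipschitz equivalent to a space of the form $\R\times B$, then the space has
exactly one bi-Lipschitz decomposition into indecomposable factors.}
Uniqueness holds in the strong sense that any bi-Lipschitz equivalence between
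two such decompositions is a product of maps between the factors.
\medskip

The measure appears in the hypothesis but not in the conclusion. This matters
because one metric space can carry mutually singular measures which each satisfy
a Poincar\'e inequality [24], so bi-Lipschitz maps cannot be assumed to preserve
the measure class on which $\X(M)$ depends.

\sub{A. Earlier decomposition theorems}

For isometries the problem is well understood. De Rham's theorem [6] treats
simply connected complete Riemannian manifolds, and Foertsch and Lytchak [7]
proved uniqueness of the isometric decomposition for all finite-dimensional
geodesic spaces. These results depend on exact metric identities which a
bi-Lipschitz map destroys.
\medskip

For more flexible maps there are two kinds of results. The first kind is
topological. Homeomorphisms of a product of Menger curves preserve the factors
[19], and Kapovich, Kleiner, and Leeb [13] used a topological splitting theorem
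for asymptotic cones to study quasi-isometries of products. Such arguments do
not apply when the factors are manifolds with non-Euclidean metrics.
\medskip

The second kind is analytic, and it is the closest to ours. Kleiner, M\"uller,
and Xie ([16], [17]) proved that quasiconformal maps, and certain more general
Sobolev maps, between products of nonabelian indecomposable Carnot groups are
products of maps. There the Pansu differential splits for algebraic reasons, and
pullbacks of invariant forms show that the permutation it induces is constant.
The second step is a real issue, since on $\R\times\R$ a map with a split,
invertible differential need not split [15].
\medskip

In our setting there is no Lie algebra and there are no invariant forms. Tangent
cones need not be unique, and they may have more vector fields than the original
space. Moreover, an indecomposable space can have decomposable tangent cones.

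\sub{B. Plan of the paper and sources}

Section 2 collects background. In section 3 we define prime spaces and prove the
analog of Euclid's lemma: the projection onto a prime factor depends on only one
variable of any other product decomposition. Section 4 contains the main
theorem, which is proven by applying this lemma to tangent cones. Examples are
given in section 5, and section 6 treats quasisymmetric maps.
\medskip

The principal outside tools are Cheeger's differentiation theorem [4], the lines
in tangent cones found by Cheeger, Kleiner, and Schioppa [5], and Le Donne's
metric version of Preiss' principle that tangents of tangents are tangents [21].
The use of $2\times2$ minors in Lemma 10 follows the Euclidean argument of [15].
The idea that a small loop which cannot be moved forces a map to split comes
from the topological work cited above.

\sec{2. PI spaces.}

\noindent{\bf A. Definitions}
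\bigskip

Metric spaces will be complete and {\it quasiconvex}: any two points are joined
by a curve whose length is at most a fixed multiple of their distance. Both
properties pass to the factors of a product. Products carry the maximum metric
unless otherwise stated. We write $X\approx Y$ for bi-Lipschitz equivalence. A
space is {\it decomposable} if it is equivalent to a product of two spaces which
each have more than one point.
\medskip

Let $L(f)$ be the Lipschitz number of $f$, and let $\Li\,f(x)$ and $\li\,f(x)$
be the upper and lower limits of $r^{-1}\sup_{d(x,x')\le r}d(f(x),f(x'))$ as
$r\to0$. On a product, $\Li_if$ denotes $\Li\,f$ computed in the $i$th variable
alone. A Borel function $g\ge0$ is an {\it upper gradient} of $f$ if
$\int_\gamma g\,ds$ bounds the change of $f$ along every rectifiable curve
$\gamma$. If $f$ is Lipschitz then $\li\,f$ is an upper gradient.

\st{Definition 1.} A Borel measure $\mu$ on $X$ is a {\it PI measure} if there
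are constants $C,\lambda,p\ge1$ such that for all $x\in X$ and $r\le1$ we have
$0<\mu(B(x,2r))\le C\mu(B(x,r))<\infty$ and
$$\diam\,f(B(x,r))\le Cr\Big({1\over\mu(B(x,\lambda r))}
\int_{B(x,\lambda r)}g^p\,d\mu\Big)^{1/p}$$
whenever $f:X\to\R$ is Lipschitz and $g$ is an upper gradient of $f$. A {\it PI
space} is a metric space which has a PI measure.\qed

For doubling measures this inequality holds for some $p$ if and only if the
usual Poincar\'e inequality of [9] holds, at bounded scales, for some $p$ ([8],
Theorem 5.1; [14], Theorem 2). So every complete doubling space with a
Poincar\'e inequality is a PI space; such spaces are automatically quasiconvex.
By chaining, the bound $r\le1$ can be replaced by any other finite bound, and so
the notion is bi-Lipschitz invariant. PI spaces are proper, and a product of PI
measures is a PI measure (see [2]). We will often use the fact that a Lipschitz
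map with $\li\,f=0$ almost everywhere is constant.

\st{Lemma 2.} {\it Let $m$ be a PI measure on $A\times B$. Then $A$ has a PI
measure $m_A$ whose null sets are the sets $Z$ for which $Z\times B$ is
$m$-null.}

\pf By doubling and quasiconvexity, the measure of a ball grows at most
exponentially with its radius. So if $w(b)=e^{-Md(b,b_0)}$ and $M$ is large,
then $m_A(Z)=\int_{Z\times B}w\,dm$ is locally finite. It has the stated null
sets.

Given $r\le1$, let $\{b_j\}$ be a maximal $r$-separated subset of $B$. For fixed
$\kappa\ge1$ the balls $B(b_j,\kappa r)$ cover $B$ with bounded overlap, and $w$
is comparable to $w(b_j)$ on the $j$th ball. Hence for any function $h\ge0$ on
$A$ the quantities
$$\int_{B(a,\kappa r)}h\,dm_A\qquad{\rm and}\qquad
\sum_jw(b_j)\int_{B((a,b_j),\kappa r)}h\,dm$$
are comparable. Taking $h=1$ shows that $m_A$ is doubling. If $g$ is an upper
gradient of $f$ on $A$ then it is also one on $A\times B$, so
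$$(\diam\,f(B(a,r)))^p\,m(B((a,b_j),\lambda r))\le
C^pr^p\int_{B((a,b_j),\lambda r)}g^p\,dm.$$
Now multiply by $w(b_j)$ and sum.\qed

We call $m_A$ the {\it marginal} of $m$. The product of the two marginals may be
singular to $m$.

\st{Lemma 3.} {\it Let $\mu$ be a PI measure on $X$ and $Z$ a null Borel set.
Every Lipschitz curve $\gamma:[0,1]\to X$ is a uniform limit of curves
$\gamma_k$ with the same endpoints such that $L(\gamma_k)\le C'L(\gamma)$ and
$\int_{\gamma_k}\chi_Z\,ds\to0$. Here $C'$ depends only on $X$ and $\mu$.}

\pf Fix $x$ and $\epsilon>0$, and let $u(x')$ be the infimum of
$\int(\epsilon+\chi_Z)\,ds$ over curves from $x$ to $x'$. Then $u$ is Lipschitz
and has the upper gradient $\epsilon+\chi_Z$. So $u(x')\le2C\epsilon\,d(x,x')$
if $d(x,x')\le1/2$. Such points are therefore joined by a curve of length at
most $3Cd(x,x')$ whose length in $Z$ is at most $3C\epsilon\,d(x,x')$. Subdivide
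$\gamma$ finely and replace each piece by a curve of this kind.\qed

\noindent{\bf B. Charts and tangent cones}
\bigskip

Let $\phi:X\to V$ be a Lipschitz map into a finite-dimensional vector space. It
is {\it independent} at $x$ if $\Li(\ell\circ\phi)(x)>0$ for every nonzero
$\ell\in V^*$. In that case a function $f$ is {\it differentiable} at $x$ if
$\Li(f-\ell\circ\phi)(x)=0$ for some, necessarily unique, $\ell=Df(x)$. We call
$\phi$ a {\it chart} for $\mu$ on a Borel set $U$ if it is independent almost
everywhere on $U$ and every Lipschitz function is differentiable almost
everywhere on $U$. Then $\dim V$ is the {\it rank} of $\mu$ on $U$. At almost
every point where two charts overlap, they agree to first order up to an
invertible linear map.

For a PI measure the directional derivatives $f\mapsto Df\cdot v$ are
weak*-continuous and locally generate Weaver's module $\X(X)$ (see [25]). So the
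rank is the fiber dimension in ([27], Theorem 10).
\medskip

A {\it tangent cone} of $X$ at $x$ is a pointed Gromov-Hausdorff limit of the
spaces $(X,d/r_k,x)$, where $r_k\to0$. After passing to a subsequence, any
finite collection of PI spaces and Lipschitz maps between them converges under
this rescaling (from vector-valued maps we first subtract the value at the base
point). We call this {\it blowing up} and mark the limits with hats. Products
blow up to products, and bi-Lipschitz equivalences to bi-Lipschitz equivalences.
The normalized measures subconverge to PI measures, even if the base point
varies with $k$ ([4], Theorem 9.6; [14], Theorem 3).

An {\it iterated tangent cone} at $x$ is obtained by taking a tangent cone at
$x$ and then, finitely many times, passing to a tangent cone at an arbitrary
point. By doubling, the Hausdorff dimensions of all iterated tangent cones of a
PI space have a common finite bound.
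\medskip

A {\it $v$-line} for $\phi$ is a Lipschitz curve $\gamma:\R\to X$ with
$\phi(\gamma(t))=\phi(\gamma(0))+tv$. Curves are given the topology of locally
uniform convergence. Say that $(X,\mu,\phi)$ is {\it ruled} if for each $v\in V$
there is a $\sigma$-finite Borel measure $P_v$ on a set of uniformly Lipschitz
$v$-lines such that $\mu$ has the same null sets as the image of $P_v\times dt$
under $(\gamma,t)\mapsto\gamma(t)$. For $v=0$ we use the constant curves.

We need the following facts. Part (a) is ([4], Theorem 4.38) together with ([5],
Theorem 1.6); part (b) is ([5], Theorem 1.11); and part (c) is ([21], Theorem
1.1).

\st{Theorem 4.} {\it Let $\mu$ be a PI measure on $X$.
\medskip
{\narrower\noindent
(a). Up to a null set, $X$ is covered by countably many sets on which $\mu$ has
a chart. The components of the charts can be taken to be distance functions
$d(\cdot,z)$.
\medskip\noindent
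(b). At almost every point of a set with chart $\phi$, every sequence $r_k\to0$
has a subsequence along which $(X,\mu,\phi)$ blows up to a ruled triple.
\medskip\noindent
(c). At almost every $x$, each iterated tangent cone at $x$ is a tangent cone at
$x$.\par}}\qed

In a ruled triple, let $\L(v)$ be the closure of the set of time translates of
lines in the support of $P_v$. Since $\mu$ has full support and $X$ is proper,
every point is $\gamma(0)$ for some $\gamma\in\L(v)$. In particular $\phi$ is
onto and is independent at every point. It follows that the rank of a PI measure
is at most the Hausdorff dimension of a tangent cone.

The next lemma extends the product formula of [27] to measures which are not
products.

\st{Lemma 5.} {\it Let $m$ be a PI measure on $A\times B$, and let $\phi_A$ and
$\phi_B$ be charts for its marginals on $U_A$ and $U_B$. Then $(\phi_A,\phi_B)$
is a chart for $m$ on $U_A\times U_B$.}

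\pf Independence follows by restricting to the two slices through a point. Give
$A\times B$ the sum metric. Each distance function is then a function on $A$
plus a function on $B$, so it is differentiable with respect to
$(\phi_A,\phi_B)$ at $m$-almost every point of $U_A\times U_B$. By Theorem 4 (a)
the same holds for every Lipschitz function.\qed

\sec{3. Prime spaces.}

Throughout this section $X_1,X_2,Y,Y'$ are PI spaces and
$$F=(G,G'):X_1\times X_2\to Y\times Y'$$
is a bi-Lipschitz homeomorphism. We write $X=X_1\times X_2$ and $x=(x_1,x_2)$.

\sub{A. Affine maps}

We begin with a metric form of a familiar algebraic description of products.

\st{Lemma 6.} {\it Suppose that $G(x)=G(x')$ implies $G(x_1,\cdot)=G(x_1',\cdot)$
and $G(\cdot,x_2)=G(\cdot,x_2')$. Then there is an equivalence
$Y\approx Z_1\times Z_2$ under which $G(x)=(G_1(x_1),G_2(x_2))$ for some maps
$G_i:X_i\to Z_i$.}

\pf Fix $o\in X$. Put $G_1(x_1)=G(x_1,o_2)$, $G_2(x_2)=G(o_1,x_2)$, and
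$Z_i=G_i(X_i)\subset Y$. By hypothesis $G(x)\mapsto(G_1(x_1),G_2(x_2))$ is a
well-defined map of $Y$ onto $Z_1\times Z_2$. It is Lipschitz because $G$ has
the Lipschitz right inverse $s=(s_1,s_2)=F^{-1}(\cdot,G'(o))$. If $y_i=G_i(x_i)$
then $G(s(y_1))=G(x_1,o_2)$ and $G(s(y_2))=G(o_1,x_2)$, so two applications of
the hypothesis give $G(s_1(y_1),s_2(y_2))=G(x)$. This exhibits a Lipschitz
inverse.\qed

\st{Lemma 7.} {\it For $i=1,2$ let $\mu_i$ be a PI measure on $X_i$ and suppose
that $(X_i,\mu_i,\phi_i)$ is ruled and that $\phi_i$ is a chart on all of $X_i$
for every PI measure. Let $\psi$ and $\psi'$ be vector-valued Lipschitz maps on
$Y$ and $Y'$ such that
$$(\psi\circ G,\psi'\circ G')=T\circ(\phi_1,\phi_2)$$
for an invertible linear map $T$, and write $\psi\circ G=A_1\phi_1+A_2\phi_2$.
If $A_1$ and $A_2$ are both nonzero then $Y$ is decomposable or $Y\approx\R$.}

\pf Let $\mu=\mu_1\times\mu_2$, $A(v_1,v_2)=A_1v_1+A_2v_2$, and $K=\ker A$. By
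Lemma 5, $\phi=(\phi_1,\phi_2)$ is a chart for every PI measure on $X$, and
hence so is $(\psi,\psi')\circ F$. Both are independent everywhere. We claim
that the following properties of a Lipschitz function $f$ on $X$ are equivalent:
\medskip
{\narrower\noindent
(i). $f$ is constant on the fibers of $G$;

\noindent(ii). $Df(x)$ vanishes on $K$ for $\mu$-almost every $x$;

\noindent(iii). $f(\gamma_1(s+c),\gamma_2(t+c))$ is independent of $c$ whenever
$(v_1,v_2)\in K$ and $\gamma_i\in\L(v_i)$.\par}
\medskip

Assume (i), so that $f=g\circ G$ with $g$ Lipschitz. If $f$ is differentiable at
$x$, then restriction to $Y\times\{G'(x)\}$ shows that $g$ is differentiable at
$G(x)$ with respect to $\psi$. So the latter holds for $\mu$-almost every $x$.
Whenever it holds we have
$$D(g\circ G)(x)=Dg(G(x))\circ A,\eqno(1)$$
and this gives (ii).

Assume (ii). For $P_{v_1}\times P_{v_2}$-almost every pair of lines, the
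Lipschitz function $h(s,t)=f(\gamma_1(s),\gamma_2(t))$ satisfies
$\partial_sh+\partial_th=0$ almost everywhere. So the identity in (iii) holds
for almost every pair. It is preserved by limits and by time translation of
either line, so it holds for all pairs.

Assume (iii). Then $Df(x)$ vanishes on $K$ at {\it every} point where it exists.
At such a point $f$ agrees to first order with a linear function of
$\psi\circ G$, and so $\Li_2(f\circ F^{-1})(F(x))=0$. These points have full
measure for a product of PI measures on $Y\times Y'$. By Fubini's theorem $f$ is
constant on almost every fiber, hence on every fiber. This proves the claim.
Applying it to $g\circ G$ for all $g$, we see that $G$ itself satisfies (iii).
\medskip

There are now two cases. Suppose first that $A_1v_1=0$ for all $(v_1,v_2)\in K$.
Then $(v_1,0)\in K$ whenever $(v_1,v_2)\in K$, so for any $z_2\in X_2$ the map
$x\mapsto G(x_1,z_2)$ satisfies (iii). It is therefore constant on the fibers of
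$G$, and by symmetry so is $x\mapsto G(z_1,x_2)$. Thus Lemma 6 applies. Neither
$Z_i$ is a point because neither $A_i$ is zero, so $Y$ is decomposable.
\medskip

Otherwise choose $(v_1,v_2)\in K$ with $w=A_1v_1\ne0$. Given $x$, choose
$\gamma_i\in\L(v_i)$ with $\gamma_i(0)=x_i$ and define
$$\Phi_t(x)=G(\gamma_1(t),x_2)=G(x_1,\gamma_2(-t)).\eqno(2)$$
The two expressions agree by (iii), so neither depends on the choice of line.
The first is Lipschitz in $x_2$ and the second is Lipschitz in $x_1$. Hence
$\Phi_t(x)$ is a Lipschitz function of $(t,x)$.

Fix $t$ and a Lipschitz function $g$ on $Y$, and let $N$ be the $\mu$-null set
of points $x$ such that $g$ is not differentiable at $G(x)$. For almost every
pair of lines and almost every $(s_1,s_2)$ we have
$(\gamma_1(s_1+t),\gamma_2(s_2))\notin N$. Thus $g$ is differentiable at
$\Phi_t(x)$ for $\mu$-almost every $x$. At such a point (1) applies at both
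$(\gamma_1(t),x_2)$ and $(x_1,\gamma_2(-t))$. We compute the partial
differential of $g\circ\Phi_t$ in $x_2$ from the first expression in (2), and
its partial differential in $x_1$ from the second. The result is
$$D(g\circ\Phi_t)(x)=Dg(\Phi_t(x))\circ A$$
almost everywhere. So $g\circ\Phi_t$ satisfies (ii), and hence (i).

It follows that $\Phi_t=S_t\circ G$, where $S_t(y)$ is a Lipschitz function of
$(t,y)\in\R\times Y$. From (2) we read off that $S_0$ is the identity,
$S_sS_t=S_{s+t}$, and $\psi\circ S_t=\psi+tw$. Choose a linear functional $\ell$
with $\ell(w)=1$ and put $h=\ell\circ\psi$ and $B=h^{-1}(0)$. Then
$(t,b)\mapsto S_t(b)$ is a Lipschitz map from $\R\times B$ to $Y$ with the
Lipschitz inverse $y\mapsto(h(y),S_{-h(y)}(y))$. So $Y\approx\R\times B$.\qed

\noindent{\bf B. The differential splits}

\st{Definition 8.} A PI space with more than one point is {\it prime} if none of
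its iterated tangent cones, at any point, is decomposable or equivalent to
$\R$.\qed

A prime space is indecomposable, and its tangent cones are prime.

\st{Proposition 9.} {\it Suppose $Y$ is prime. Let $\mu_i$ be PI measures on
$X_i$ and let $g$ be a Lipschitz map from $Y$ into a finite-dimensional vector
space. Then at $\mu_1\times\mu_2$-almost every point either $\Li_1(g\circ G)=0$
or $\Li_2(g\circ G)=0$.}

\pf Fix $D$, and consider all data for which the iterated tangent cones of $X$
have Hausdorff dimension at most $D$. We show by downward induction on $n$ that
the conclusion holds at almost every point where $\mu=\mu_1\times\mu_2$ has rank
$n$. For $n>D$ there is nothing to prove.

Let $\phi_i$ be charts for $\mu_i$ of ranks $n_i$, with $n_1+n_2=n$, and let
$\psi$ and $\psi'$ be charts for the marginals of $F_*\mu$. By Lemma 5, both
$(\phi_1,\phi_2)$ and $(\psi,\psi')\circ F$ are charts for $\mu$. At almost
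every point $x$ of their common domain they are related to first order by an
invertible linear map $T$. Let $A_1$ and $A_2$ be the blocks of $T$ which give
$\psi\circ G$. Since $g$ is differentiable with respect to $\psi$ at $G(x)$ for
almost every $x$, it suffices to show that $A_1=0$ or $A_2=0$.

We may assume that Theorem 4 (b) applies at $x_1$ and $x_2$. Blow up at $x$. We
obtain ruled triples $(\hat X_i,\hat\mu_i,\hat\phi_i)$ and a bi-Lipschitz
homeomorphism $\hat F$ such that
$(\hat\psi,\hat\psi')\circ\hat F=T\circ(\hat\phi_1,\hat\phi_2)$. As $\hat\phi_i$
is independent everywhere, every PI measure on $\hat X_i$ has rank at least
$n_i$.

Suppose that for both $i$, every PI measure on $\hat X_i$ has rank exactly $n_i$
almost everywhere. Then $\hat\phi_i$ is a chart for all of these measures. Since
$\hat Y$ is a tangent cone of a prime space, Lemma 7 shows that $A_1=0$ or
$A_2=0$.

If not, some product of PI measures on $\hat X_1\times\hat X_2$ has rank greater
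than $n$ on a set of positive measure. The induction hypothesis, applied to
$\hat F$ and $\hat\psi$, then provides a point and an index $i$ for which
$\Li_i(A_1\hat\phi_1+A_2\hat\phi_2)=0$. By independence $A_i=0$.\qed

\noindent{\bf C. The map splits}
\bigskip

It remains to show that the alternative in Proposition 9 cannot change from
point to point.

\st{Lemma 10.} {\it Let $u:X_1\times X_2\to\R^2$ be Lipschitz, and suppose that
$\Li_1u=0$ or $\Li_2u=0$ at almost every point for a product
$\mu_1\times\mu_2$ of PI measures. Then for any Lipschitz curves
$\gamma_i:[0,1]\to X_i$, the Jacobian of $u\circ(\gamma_1\times\gamma_2)$
vanishes almost everywhere.}

\pf Let $Z$ be a null Borel set off which the alternative holds. For any pair of
curves, the absolute value of the Jacobian at $(s,t)$ is almost everywhere at
most $L(u)^2\chi_Z(\gamma_1(s),\gamma_2(t))$ times the product of the two
speeds.

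The set $Z_1$ of points $x_1$ over which the slice of $Z$ has positive measure
is $\mu_1$-null. Use Lemma 3 to approximate $\gamma_1$ by a curve $\eta_1$ whose
length in $Z_1$ is at most $\epsilon$. By Fubini's theorem
$$Z_2=\Big\{x_2:\int_{\eta_1}(1-\chi_{Z_1})\chi_Z(\cdot,x_2)\,ds>0\Big\}$$
is $\mu_2$-null. Approximate $\gamma_2$ by a curve $\eta_2$ whose length in
$Z_2$ is at most $\epsilon$. The Jacobian of $u\circ(\eta_1\times\eta_2)$ then
has $L^1$-norm $O(\epsilon)$. These maps converge uniformly to
$u\circ(\gamma_1\times\gamma_2)$ with bounded Lipschitz numbers, so their
Jacobians converge to its Jacobian as distributions.\qed

\st{Lemma 11.} {\it Every nonempty open subset of a prime space contains a
rectifiable simple closed curve.}

\pf Passing to the length metric, we may assume the space is geodesic. Fix a PI
measure and a geodesic segment $\alpha$ in the open set. Points have measure
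zero. So if $\alpha$ had positive measure it would have an interior density
point, and by doubling the tangent cone there would be $\R$. Thus $\alpha$ is
null. By Lemma 3 its endpoints are joined within the open set by a rectifiable
curve, and hence by a rectifiable arc, which does not contain $\alpha$. The
union of two distinct arcs with the same endpoints contains a simple closed
curve.\qed

\st{Theorem 12.} {\it Let $F=(G,G'):X_1\times X_2\to Y\times Y'$ be a
bi-Lipschitz homeomorphism between products of PI spaces. If $Y$ is prime then
$G$ depends on only one of the two variables.}

\pf Suppose not. Then there are $x_1$ and $x_2$ such that $G(x_1,\cdot)$ and
$G(\cdot,x_2)$ are both nonconstant. Let $F(x)=(y,y')$, and choose $z_1$ and
$z_2$ so that $G(x_1,z_2)$ and $G(z_1,x_2)$ both differ from $y$. There are open
neighborhoods $U_i$ of $x_i$ and $V$ of $y$ such that $G(U_1\times\{z_2\})$ and
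$G(\{z_1\}\times U_2)$ miss $V$, and $F^{-1}(V\times\{y'\})\subset U_1\times U_2$.

Let $\tau:[0,1]\to V$ be a simple closed Lipschitz curve, and let $g$ be a
Lipschitz function on $Y$ which is not constant on $\tau$. Lipschitz functions
supported in $V$ restrict to a dense set of continuous functions on $\tau$, so
one of them, say $f$, satisfies $\int_\tau f\,dg\ne0$. Put
$\omega=(f\circ G)\,d(g\circ G)$ and let $c=(c_1,c_2)=F^{-1}(\tau,y')$.

By Proposition 9, Lemma 10 applies to $u=(f\circ G,g\circ G)$. So the pullback
of $\omega$ to any product of two Lipschitz curves is closed. Green's theorem on
half of the square $c_1\times c_2$ gives
$$\int_\tau f\,dg=\int_c\omega=\int_{c_1\times\{c_2(0)\}}\omega
+\int_{\{c_1(1)\}\times c_2}\omega.$$
Join $c_2(0)$ to $z_2$ by a Lipschitz curve $\gamma$ and apply Green's theorem
on $c_1\times\gamma$. Two sides cancel because $c_1$ is closed, so the first
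term on the right equals the integral of $\omega$ over $c_1\times\{z_2\}$. That
is zero, since $f\circ G$ vanishes there. The second term is zero in the same
way, and we have a contradiction.\qed

Note that Theorem 12 places no condition on the tangent cones of $X_1$, $X_2$,
or $Y'$.

\sec{4. Unique factorization.}

\noindent{\bf A. Factoring tangent cones}

\st{Definition 13.} For a PI space $X$, let $E(X)$ be the set of points at which
some iterated tangent cone is equivalent to $\R\times B$ for some space $B$,
possibly a point. We call $X$ {\it purely non-Euclidean} if $E(X)$ is null for
some PI measure.\qed

By Theorem 4 (c), this is the same as asking that at almost every point no
ordinary tangent cone have that form.

\st{Proposition 14.} {\it At every point $x$ of a PI space some iterated tangent
cone is equivalent to $\R^k\times P_1\times\cdots\times P_n$ with the $P_j$
prime. If $x\notin E(X)$ then $k=0$. For any PI measure, at almost every point
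this cone is a tangent cone.}

\pf A product of $N$ quasiconvex spaces with more than one point has Hausdorff
dimension at least $N$. So among the decompositions of iterated tangent cones at
$x$ there are some with the greatest number of factors. Among these choose one
with the greatest number of factors equivalent to $\R$. The factors are PI
spaces by Lemma 2. If one of them were neither a line nor prime, we could blow
up the whole product further and increase one of the two numbers. The last
assertion is Theorem 4 (c).\qed

Let $Z=P_1\times\cdots\times P_n$ be a product of primes, let $W$ be a PI space,
and let $F=(F_1,F_2):Z\times W\to Y_1\times Y_2$ be a bi-Lipschitz
homeomorphism. By Theorem 12, the $P_j$-coordinate of $F^{-1}(y_1,y_2)$ is a
function of $y_e$ for exactly one $e\in\{1,2\}$. We call $e$ the {\it label} of
$P_j$.

\st{Lemma 15.} {\it (a). If $W$ is a point, then $F_e$ depends only on the
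factors labelled $e$, and it is an equivalence between their product and $Y_e$.

(b). If $E(W)=\emptyset$, then $F_e$ does not depend on those $P_j$ whose label
is not $e$.}

\pf (a). After grouping the factors by label, $F^{-1}$ is the product of a map
on $Y_1$ and a map on $Y_2$. Each of these must be a bi-Lipschitz homeomorphism.

(b). By Proposition 14 there is a dense set of points $w\in W$ at which some
tangent cone is a product of primes. Fix such a point and any $z\in Z$, and blow
up at $(z,w)$ along the corresponding scales. The domain of $\hat F$ is a
product of primes, and $\hat P_j$ has the same label as $P_j$. If this label is
not $e$, then by (a) $\hat F_e$ does not depend on $\hat P_j$. So $\li\,F_e$,
computed in the $P_j$-variable, is zero at $(z,w)$. As $z$ was arbitrary,
$F_e(\cdot,w)$ does not depend on $P_j$. By continuity this holds for every
$w$.\qed

\st{Lemma 16.} {\it For PI spaces $A$ and $B$ we have
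$E(A\times B)=(E(A)\times B)\cup(A\times E(B))$.}

\pf The right side is clearly contained in the left. Suppose $a\notin E(A)$ and
$b\notin E(B)$, but some iterated tangent cone $\hat A\times\hat B$ at $(a,b)$
has a factor $\R$. This factor survives further blowing up. So by Proposition
14, used once for each of $\hat A$ and $\hat B$, we may assume both are products
of primes. By Lemma 15 (a), $\R$ is then a product of primes. But $\R$ is
indecomposable and is not prime.\qed

\noindent{\bf B. The decomposition theorem}
\bigskip

Theorem 12 can be applied to limits taken along arbitrary sequences of base
points, where no differentiation theorem is available. This allows us to compare
the behavior of a map at distant points.

\st{Lemma 17.} {\it Let $F:X_1\times X_2\to Y_1\times Y_2$ be a bi-Lipschitz
homeomorphism between products of PI spaces. Suppose $(X_1,d/r_k,x_1)$ converges
to $Z\approx P_1\times\cdots\times P_n$, a product of primes. Then after passing
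to a subsequence of $(r_k)$, each $P_j$ has the same label in every blow-up of
$F$ along these scales at every point of $\{x_1\}\times X_2$.}

\pf Fix maps $\theta_k:X_1\to Z$ which realize the convergence; all blow-ups are
taken using them. Fix $j$, and let $q_k:Y_1\times Y_2\to P_j$ be the composition
of $F^{-1}$, the projection onto $X_1$, $\theta_k$, and the projection onto
$P_j$. For $z\in X_2$ write $F(x_1,z)=(y_1,y_2)$ and set
$$\delta^1_k(z)=\diam\,q_k(B(y_1,r_k)\times\{y_2\}),\qquad
\delta^2_k(z)=\diam\,q_k(\{y_1\}\times B(y_2,r_k)).$$
Let $e_k(z)=1$ if $\delta^1_k(z)>\delta^2_k(z)$ and let $e_k(z)=2$ otherwise.

Let $(z_k)$ be any sequence in $X_2$, and suppose that the rescalings of $F$
based at $(x_1,z_k)$ converge along a subsequence. The limit is a bi-Lipschitz
homeomorphism $Z\times\hat X_2\to\hat Y_1\times\hat Y_2$ between products of PI
spaces, so it gives $P_j$ a label $e$. The limit of the $q_k$ is an open map
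onto $P_j$ which depends only on $\hat y_e$. Hence along the subsequence
$\delta^e_k(z_k)$ is eventually bounded away from zero, while the other diameter
tends to zero. So $e_k(z_k)=e$ eventually. The same reasoning applies at any
other point of the limit space. Thus if $d(z_k,z_k')\le r_k$ then
$e_k(z_k')=e$ eventually as well.

If $e_k$ were nonconstant for infinitely many $k$, then by connectedness of
$X_2$ we could find $z_k$ and $z_k'$ within $r_k$ of each other with
$e_k(z_k)\ne e_k(z_k')$. This contradicts the last paragraph. So $e_k$ is
constant on $X_2$ for large $k$. Pass to a subsequence on which this constant is
independent of $k$, for each $j$.\qed

\st{Theorem 18.} {\it Let $X_1\times X_2$ be a purely non-Euclidean PI space and
let $F:X_1\times X_2\to Y_1\times Y_2$ be a bi-Lipschitz homeomorphism onto a
product of metric spaces. Then there are spaces $Z_{ie}$ and bi-Lipschitz
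equivalences
$$X_i\approx Z_{i1}\times Z_{i2},\qquad Y_e\approx Z_{1e}\times Z_{2e}
\qquad(i,e=1,2)$$
under which $F$ becomes the obvious rearrangement of coordinates.}

\pf All four factors are PI spaces by Lemma 2, and we may assume none is a
point. Let $X=X_1\times X_2$, and let $m$ be a PI measure for which $E(X)$ is
null. Let $\nu$ be the measure on $X$ which corresponds under $F$ to the product
of the marginals of $F_*m$. It is a PI measure. Lemma 16, applied to
$Y_1\times Y_2$, shows that $E(X)$ is $\nu$-null. Applied to $X_1\times X_2$, it
then shows that each $E(X_i)$ is null for the marginal of $\nu$. So by
Proposition 14, for $\nu$-almost every $x$ some tangent cone of $X_1$ at $x_1$
is a product of primes.
\medskip

Fix $z_2\in X_2-E(X_2)$ and define $h:X\to Y_1$ by $h(x)=F_1(x_1,z_2)$. We claim
that $h$ is constant on the fibers of $F_1$.

Let $x$ be a point of the kind just described, and choose scales as in Lemma 17.
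Write the tangent cone of $X_1$ as $A\times B$, where $A$ and $B$ are the
products of the primes labelled 1 and 2. Blow up $F$ at both $(x_1,x_2)$ and
$(x_1,z_2)$ along a common subsequence. The labels are the same at the two
points.

The tangent cone $W$ of $X_2$ at $z_2$ satisfies $E(W)=\emptyset$. So by Lemma
15 (b) the blow-up of $F_1$ at $(x_1,z_2)$ does not depend on $B$. Consequently
the blow-up $\hat h$ of $h$ at $x$ depends only on $A$. On the other hand, in
the blow-up at $x$ the $A$-coordinate is a function of $\hat y_1$, by the
definition of the labels. Thus $\hat h\circ\hat F^{-1}$ does not depend on
$\hat y_2$.

This shows that $\li(h\circ F^{-1})$, computed in the second variable, vanishes
at $F(x)$. It therefore vanishes almost everywhere for a product of PI measures
on $Y_1\times Y_2$. So $h\circ F^{-1}(y_1,\cdot)$ is constant for almost every
$y_1$, hence for every $y_1$. This proves the claim.
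\medskip

The complement of $E(X_2)$ is dense, so $F_1(x)=F_1(x')$ implies
$F_1(x_1,\cdot)=F_1(x_1',\cdot)$. The same holds with the roles of $X_1$ and
$X_2$ exchanged, and with $F_2$ in place of $F_1$. By Lemma 6 we have
$Y_e\approx Z_{1e}\times Z_{2e}$ and $F_e(x)=(F_{1e}(x_1),F_{2e}(x_2))$. Up to
rearrangement, $F$ is now the product of the two maps
$(F_{i1},F_{i2}):X_i\to Z_{i1}\times Z_{i2}$. Each of these must be a
bi-Lipschitz homeomorphism.\qed

\st{Corollary 19.} {\it Every purely non-Euclidean PI space is equivalent to a
finite product $X_1\times\cdots\times X_n$ of indecomposable spaces with more
than one point. If $F$ is a bi-Lipschitz homeomorphism from this product onto
another such product $Y_1\times\cdots\times Y_l$, then $l=n$ and, after
reordering,
$$F(x_1,\ldots,x_n)=(F_1(x_1),\ldots,F_n(x_n))$$
for bi-Lipschitz homeomorphisms $F_i:X_i\to Y_i$.}

\pf The number of factors in a decomposition is bounded by the dimension of a
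tangent cone, so a decomposition with the most factors gives existence. Apply
Theorem 18 to $X_i$ and $Y_j$, each paired with the product of the remaining
factors. As $Y_j$ is indecomposable, the $j$th component of $F$ either depends
only on $x_i$ or does not depend on $x_i$. So each component depends on exactly
one variable. It follows that $X_i$ is equivalent to the product of those $Y_j$
whose component depends on $x_i$, and there must be exactly one of these.\qed

We do not know whether the Poincar\'e inequality can be dropped, that is,
whether a similar theorem holds for all doubling quasiconvex spaces.

\sec{5. Examples.}

By Lemma 16, a finite product of purely non-Euclidean spaces is purely
non-Euclidean. So the following examples can be combined freely.

\sub{A. Fractals}

\st{Proposition 20.} {\it An Ahlfors $Q$-regular PI space with $Q>1$ is prime in
each of the following cases:
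\medskip
{\narrower\noindent
(a). $Q<2$;

\noindent(b). its iterated tangent cones have topological dimension one;

\noindent(c). each iterated tangent cone has a PI measure which has rank one on
a set of positive measure.\par}}

\pf The iterated tangent cones are $Q$-regular, so none is a line. A
decomposable PI space contains a bi-Lipschitz square, which is impossible in
cases (a) and (b). On a geodesic space with more than one point a distance
function has $\Li=1$, so the rank of any PI measure is at least one. By Lemma 5
every PI measure on a decomposable space therefore has rank at least two. This
settles (c).\qed

Case (b) includes Laakso's spaces [20] and the boundaries of hyperbolic
buildings studied in [3]. Regarding (c), rank one is compatible with any
topological dimension [18].

\sub{B. Sub-Riemannian metrics}

\st{Proposition 21.} {\it A Carnot group is purely non-Euclidean if and only if
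it has no abelian direct factor. It is prime if and only if it is nonabelian and
is not a direct product of two nontrivial Carnot groups.}

\pf A Carnot group $H$ is its own tangent cone. So it suffices to show that an
equivalence $H\approx A\times B$, with neither factor a point, yields a
nontrivial direct product decomposition, and that one group in it is $\R$ if
$A=\R$.

Define $\pi:H\times H\to H$ by $\pi((a,b),(a',b'))=(a,b')$. The projection
$\phi$ onto the first layer is a chart for Haar measure [23]. By Lemma 5, at
almost every point it agrees to first order with a product chart, up to an
invertible linear map. Translate such a point to the identity. Then a blow-up
$\hat\pi:H\times H\to H$ of $\pi$ satisfies
$$\phi(\hat\pi(x,x'))=\Pi\phi(x)+(1-\Pi)\phi(x'),$$
where $\Pi$ is a projection other than 0 and 1. It has rank one if $A=\R$.

A Pansu differential of $\hat\pi$ is a graded homomorphism
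$(x,x')\mapsto\alpha(x)\beta(x')$, where $\alpha$ and $\beta$ act on the first
layer by $\Pi$ and $1-\Pi$. Graded homomorphisms are determined by the first
layer. So $\alpha$ and $\beta$ are idempotent, each annihilates the range of the
other, and $\alpha(x)\beta(x)=x$. Thus $H=\alpha(H)\times\beta(H)$.\qed

A compact connected equiregular sub-Riemannian manifold is a PI space [12], and
its tangent cones are Carnot groups [22]. So Corollary 19 applies whenever
almost all of these groups have no abelian factor. They may vary from point to
point, and they may be decomposable when the manifold is not.

\sec{6. Quasisymmetric maps.}

In this section all spaces have more than one point, are Ahlfors regular, and
satisfy a $(1,1)$-Poincar\'e inequality at all scales with respect to Hausdorff
measure. This class is closed under products, and we may take the metrics to be
geodesic. A homeomorphism $F$ is {\it quasisymmetric} if there is a
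homeomorphism $\eta$ of $[0,\infty)$ such that $d(x,a)\le t\,d(x,b)$ implies
$d(F(x),F(a))\le\eta(t)\,d(F(x),F(b))$.

We use the following facts about such a map. Its domain and range have the same
dimension $Q$ [26]. If $Q>1$, then $F$ and $F^{-1}$ preserve null sets, so the
volume derivative $J$ is positive almost everywhere; and for Lipschitz $h$ the
function $f=h\circ F$ belongs locally to the Sobolev space $N^{1,Q}$, with
$\Li\,f\le CL(h)J^{1/Q}$ almost everywhere ([9], [10]). Hence $f$ has a
differential $df$ almost everywhere [1], and on each ball $(f,df)$ is a limit in
$L^Q$ of the corresponding pairs for Lipschitz functions [11]. We regard
differentials as sections of the cotangent bundle, normed by $|df|=\Li\,f$. On a
product, Lemma 5 lets us write $df=(d_1f,d_2f)$.

\st{Theorem 22.} {\it Let $F=(G,G'):X_1\times X_2\to Y\times Y'$ be a
quasisymmetric homeomorphism between products of spaces in this class. If $Y$ is
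prime then $G$ depends on only one of the two variables.}

\pf Geodesic segments in $Y$ are null, by the proof of Lemma 11. So $Y$ has
dimension greater than one and $Q>2$. Let $p=Q/2$ and let $q$ be the conjugate
exponent. Let $f_0$ and $g_0$ be Lipschitz functions on $Y$ and put
$f=f_0\circ G$, $g=g_0\circ G$, and $\omega_i=f\,d_ig$.

The measure of $F(B)$ is comparable to $(\diam\,F(B))^Q$ for every ball $B$. So
at a Lebesgue point of $J$ where $J>0$, the rescalings of $F$ subconverge to a
bi-Lipschitz homeomorphism. Theorem 12 applies to it. Hence at almost every
point either $d_1f=d_1g=0$ or $d_2f=d_2g=0$.
\medskip

Let $B_i\subset X_i$ be a ball. Since $X_i$ is geodesic, a $(p,p)$-Poincar\'e
inequality holds on $B_i$ with no enlargement of the ball ([8], section 9). Say
that an $L^q$ vector field $\xi$ on $B_i$ has {\it boundary}
$\theta\in L^q(B_i)$ if $\int du(\xi)=\int\theta u$ for all Lipschitz $u$. By
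the Hahn-Banach theorem every $\theta$ of mean zero is a boundary. Also, an
$L^p$ form which annihilates all fields with boundary zero lies in the closure
$\E(B_i)$ of the differentials of Lipschitz functions. Each form in $\E(B_i)$
has a primitive of mean zero in $L^p(B_i)$, depending linearly and continuously
on the form.

If $\xi_i$ has boundary $\theta_i$ then, integrating over $B_1\times B_2$,
$$\int\big(d_1f(\xi_1)\,d_2g(\xi_2)-d_2f(\xi_2)\,d_1g(\xi_1)\big)
=\int\big(\theta_1\,\omega_2(\xi_2)-\theta_2\,\omega_1(\xi_1)\big).$$
To see this, first replace $f$ by any Lipschitz function and $g$ by a product
$g_1(x_1)g_2(x_2)$ of Lipschitz functions. The identity then follows by applying
the definition of boundary to $fg_1$ and $fg_2$. It extends to all Lipschitz $g$
by weak*-continuity of the differential, since by partitions of unity $g$ is a
uniform limit of uniformly Lipschitz sums of such products. It extends to our
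$f$ and $g$ by approximation, since $2/Q+1/q=1$. For these functions the left
side is zero, so
$$\int\theta_1\,\omega_2(\xi_2)=\int\theta_2\,\omega_1(\xi_1).\eqno(3)$$

Suppose the theorem fails, and choose $x$, $y$, $y'$, $z_1$, $z_2$ as in the
proof of Theorem 12. There are small balls $B_i$ about $x_i$ and $B_i'$ about
$z_i$, and a neighborhood $V$ of $y$, such that $G(B_1\times B_2')$ and
$G(B_1'\times B_2)$ miss $V$. Let $f_0$ be supported in $V$.

Let $\xi_1$ be a field on $B_1$ with boundary zero, and use (3) with a large
ball of $X_2$ which contains $B_2$ and $B_2'$. We find that
$\int_{B_1}\omega_1(\xi_1)$, as a function of the second variable, is almost
everywhere constant. It vanishes on $B_2'$, so it is zero. By separability,
$\omega_1$ belongs to $\E(B_1)$ on almost every slice of $B_1\times B_2$. Let
$u_1$ be its slicewise primitive, and define $u_2$ from $\omega_2$ in the same
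way. Now (3) says that $\int\theta_1\theta_2(u_1-u_2)=0$ whenever both
$\theta_i$ have mean zero. So $u_1-u_2$ is a function of the first variable plus
a function of the second. Subtracting the latter from $u_1$ gives one function
$u$ with $d_iu=\omega_i$ on almost every slice, for both $i$.
\medskip

For $z$ near $x$ and $r$ small, put $v_z=u-f(z)(g-g(z))$ and
$\delta(z,r)=\diam\,F(B(z,r))$. On $B(z,r)$ we have
$|d_iv_z|\le C\delta(z,r)J^{1/Q}$, and the mean of $J$ is at most
$C(\delta(z,r)/r)^Q$. The Poincar\'e inequality in each variable shows that the
mean oscillation of $v_z$ on $B(z,r)$ is at most $C\delta(z,r)^2$. By
quasisymmetry $\delta(z,2^{-k}r)/\delta(z,r)$ decays geometrically in $k$. So
the means of $v_z$ on $B(z,r)$ converge as $r\to0$ to a number $\tilde u(z)$,
with error at most $C\delta(z,r)^2$.

Let $r=d(z,z')$, and compare means on $B(z',r)\subset B(z,2r)$ using the
identity
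$$v_{z'}-v_z=f(z)(g(z')-g(z))+(f(z)-f(z'))(g-g(z')).$$
Since $\delta(z,2r)\le Cd(F(z),F(z'))$, we obtain
$$|\tilde u(z')-\tilde u(z)-f(z)(g(z')-g(z))|\le Cd(F(z),F(z'))^2.$$
This holds on a neighborhood of $x$ which does not depend on $f_0$ or $g_0$. Let
$\tau$ be a rectifiable simple closed curve in $V$ close to $y$, and sum the
inequality along fine partitions of $F^{-1}(\tau,y')$. We get
$\int_\tau f_0\,dg_0=0$. But as in Theorem 12, $f_0$ and $g_0$ can be chosen so
that this integral is nonzero.\qed

\st{Corollary 23.} {\it A quasisymmetric homeomorphism between finite products
of prime spaces in this class is, after reordering, a product of homeomorphisms
between the factors. If there are at least two factors it is bi-Lipschitz.}

\pf The first statement follows from Theorem 22 as in Corollary 19. For the
second, fix a Lebesgue point $o$ of $J$ with $J(o)>0$. Then
$d(F_j(o_j),F_j(b))$ is comparable to $d(o_j,b)$ for $b$ near $o_j$. Let
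$i\ne j$, let $a,a'\in X_i$ be close, and choose $b$ with $d(o_j,b)=d(a,a')$.
Quasisymmetry at a point with coordinates $a$ and $o_j$ shows that
$d(F_i(a),F_i(a'))$ is comparable to $d(F_j(o_j),F_j(b))$, hence to $d(a,a')$.
The constants do not depend on $a$, so $F_i$ and its inverse are Lipschitz by
quasiconvexity.\qed

By Proposition 21, Corollary 23 contains the product theorem of [16] for
quasisymmetric homeomorphisms of entire Carnot groups. We have not proven a
quasisymmetric version of Theorem 18 for factors which are not prime.
\bigskip\bigskip

\parskip=\medskipamount

[1] Z.\ M.\ Balogh, K.\ Rogovin, and T.\ Z\"urcher, The Stepanov
differentiability theorem in metric measure spaces, {\it J.\ Geom.\ Anal.\
\bf 14} (2004), 405-422.

[2] A.\ Bj\"orn and J.\ Bj\"orn, Tensor products and sums of $p$-harmonic
functions, quasiminimizers and $p$-admissible weights, {\it Proc.\ Amer.\ Math.\
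Soc.\ \bf 146} (2018), 5195-5203.

[3] M.\ Bourdon and H.\ Pajot, Poincar\'e inequalities and quasiconformal
structure on the boundary of some hyperbolic buildings, {\it Proc.\ Amer.\
Math.\ Soc.\ \bf 127} (1999), 2315-2324.

[4] J.\ Cheeger, Differentiability of Lipschitz functions on metric measure
spaces, {\it Geom.\ Funct.\ Anal.\ \bf 9} (1999), 428-517.

[5] J.\ Cheeger, B.\ Kleiner, and A.\ Schioppa, Infinitesimal structure of
differentiability spaces, and metric differentiation, {\it Anal.\ Geom.\ Metr.\
Spaces \bf 4} (2016), 104-159. (Numbering as in arXiv:1503.07348.)

[6] G.\ de Rham, Sur la r\'eductibilit\'e d'un espace de Riemann, {\it Comment.\
Math.\ Helv.\ \bf 26} (1952), 328-344.

[7] T.\ Foertsch and A.\ Lytchak, The de Rham decomposition theorem for metric
spaces, {\it Geom.\ Funct.\ Anal.\ \bf 18} (2008), 120-143.

[8] P.\ Haj\l asz and P.\ Koskela, Sobolev met Poincar\'e, {\it Mem.\ Amer.\
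Math.\ Soc.\ \bf 145} (2000), no.\ 688.

[9] J.\ Heinonen and P.\ Koskela, Quasiconformal maps in metric spaces with
controlled geometry, {\it Acta Math.\ \bf 181} (1998), 1-61.

[10] J.\ Heinonen, P.\ Koskela, N.\ Shanmugalingam, and J.\ T.\ Tyson, Sobolev
classes of Banach space-valued functions and quasiconformal mappings, {\it J.\
Anal.\ Math.\ \bf 85} (2001), 87-139.

[11] ---------, {\it Sobolev Spaces on Metric Measure Spaces}, Cambridge (2015).

[12] D.\ Jerison, The Poincar\'e inequality for vector fields satisfying
H\"ormander's condition, {\it Duke Math.\ J.\ \bf 53} (1986), 503-523.

[13] M.\ Kapovich, B.\ Kleiner, and B.\ Leeb, Quasi-isometries and the de Rham
decomposition, {\it Topology \bf 37} (1998), 1193-1211.

[14] S.\ Keith, Modulus and the Poincar\'e inequality on metric measure spaces,
{\it Math.\ Z.\ \bf 245} (2003), 255-292.

[15] B.\ Kleiner, S.\ M\"uller, L.\ Sz\'ekelyhidi, Jr., and X.\ Xie, Sobolev
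mappings of Euclidean space and product structure, arXiv:2603.05979.

[16] B.\ Kleiner, S.\ M\"uller, and X.\ Xie, Pansu pullback and rigidity of
mappings between Carnot groups, arXiv:2004.09271.

[17] ---------, Pansu pullback and exterior differentiation for Sobolev maps on
Carnot groups, arXiv:2007.06694.

[18] B.\ Kleiner and A.\ Schioppa, PI spaces with analytic dimension 1 and
arbitrary topological dimension, {\it Indiana Univ.\ Math.\ J.\ \bf 66} (2017),
495-546.

[19] K.\ Kuperberg, W.\ Kuperberg, and W.\ R.\ R.\ Transue, On the 2-homogeneity
of Cartesian products, {\it Fund.\ Math.\ \bf 110} (1980), 131-134.

[20] T.\ J.\ Laakso, Ahlfors $Q$-regular spaces with arbitrary $Q>1$ admitting
weak Poincar\'e inequality, {\it Geom.\ Funct.\ Anal.\ \bf 10} (2000), 111-123.

[21] E.\ Le Donne, Metric spaces with unique tangents, {\it Ann.\ Acad.\ Sci.\
Fenn.\ Math.\ \bf 36} (2011), 683-694.

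[22] J.\ Mitchell, On Carnot-Carath\'eodory metrics, {\it J.\ Differential
Geom.\ \bf 21} (1985), 35-45.

[23] P.\ Pansu, M\'etriques de Carnot-Carath\'eodory et quasiisom\'etries des
espaces sym\'etriques de rang un, {\it Ann.\ Math.\ \bf 129} (1989), 1-60.

[24] A.\ Schioppa, Poincar\'e inequalities for mutually singular measures,
{\it Anal.\ Geom.\ Metr.\ Spaces \bf 3} (2015), 40-45.

[25] ---------, Derivations and Alberti representations, {\it Adv.\ Math.\
\bf 293} (2016), 436-528.

[26] J.\ T.\ Tyson, Quasiconformality and quasisymmetry in metric measure
spaces, {\it Ann.\ Acad.\ Sci.\ Fenn.\ Math.\ \bf 23} (1998), 525-548.

[27] N.\ Weaver, Lipschitz algebras and derivations II: exterior
differentiation, {\it J.\ Funct.\ Anal.\ \bf 178} (2000), 64-112.

\end
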